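\documentclass[12pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=2cm,right=2cm,top=2cm,bottom=2cm]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defi}[thm]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spec}{sp}
\DeclareMathOperator{\im}{Im}

\title{Absolutely continuous spectrum of two-valued aperiodic potentials in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A theorem of Kotani says that an ergodic Schr\"odinger operator on $\Z$ with a finitely valued aperiodic potential has no absolutely continuous spectrum. We show that this fails on $\Z^2$, for a two-valued, strictly ergodic potential without any period, which is linearly repetitive up to a logarithmic factor. At large coupling, an arbitrarily large proportion of the states can be made absolutely continuous. We also give a primitive substitution whose fixed point has absolutely continuous spectrum.
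\end{abstract}

\tableofcontents

\bigskip
\centerline{\bf Introduction}
\bigskip

Aperiodic potentials with finitely many values are the standard models of quasicrystals. On the line, they never produce absolutely continuous spectrum. Kotani \cite{Ko} proved this for ergodic families, and Remling \cite{Re} removed the ergodicity; see \cite{Da} for a survey. Both proofs rely on transfer matrices and Weyl functions, which are not available in the plane. Whether a quasicrystal of higher dimension can carry absolutely continuous spectrum is one of the basic questions of the subject (see \cite{DEG,DGS}).

The question makes sense only if aperiodicity is required in every direction, since a potential which ignores one coordinate is handled by the Fourier transform. We thus call a subshift $\Omega\subset\{0,1\}^{\Z^2}$ \emph{aperiodic} if none of its elements has a non-zero period. Its \emph{repetitivity} $R(n)$ is the least $R$ such that each $n\times n$ block seen in $\Omega$ occurs in each $R\times R$ block seen in $\Omega$. For $\lambda>0$ and $\omega\in\Omega$, we consider on $\ell^2(\Z^2)$ the operator
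\[
H_\omega=H_0-\lambda\omega,\qquad (H_0\psi)(n)=\sum_{m\sim n}\big(\psi(n)-\psi(m)\big).
\]
Let $\rho$ be the density of states of $H_0$, and put $N(\lambda)=\int_0^\lambda\rho$. Thus $N(\lambda)>0$, and $N(\lambda)=1$ for $\lambda\ge8$. We write $\Pi_{ac}(\omega)$ for the projection onto the absolutely continuous subspace of $H_\omega$.

\medskip
\noindent$\bullet$ \textbf{Main Theorem.} Let $\lambda>0$ and $0<\varepsilon<N(\lambda)$.
\begin{enumerate}
\item[(i)] There is a minimal aperiodic subshift $\Omega\subset\{0,1\}^{\Z^2}$, with a unique invariant probability measure $\bP$ and with $R(n)=O(n\log^6n)$, such that $H_\omega$ has absolutely continuous spectrum for $\bP$-almost every $\omega$. Moreover,
\[
\int_\Omega\langle\delta_0,\Pi_{ac}(\omega)\delta_0\rangle\,d\bP(\omega)\ \ge\ N(\lambda)-\varepsilon .
\]
\item[(ii)] There is a primitive square substitution on $\{0,1\}$, whose subshift is aperiodic and has $R(n)=O(n)$, with a fixed point $\omega^*$ such that $\langle\delta_0,\Pi_{ac}(\omega^*)\delta_0\rangle\ge N(\lambda)-\varepsilon$.
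\end{enumerate}

\medskip
So the theorems of Kotani and Remling have no analog in dimension two, nor in any higher dimension (Corollary \ref{cor_dim}).

The closest earlier result is due to Damanik, Gorodetski and Solomyak \cite{DGS}. They showed that the density of states of the square Fibonacci Hamiltonian is absolutely continuous for almost all pairs of small couplings. That statement concerns an average of spectral measures, and it does not determine the spectral type. Absolutely continuous spectrum is known for sums of two singular one-dimensional operators with sparse potentials \cite{Si}, which are not ergodic. It is also known for limit-periodic potentials with rapidly converging approximants \cite{AS,KL}, and it has recently been announced for the weakly disordered Anderson model with uniform distribution in dimension at least three \cite{OAI}. In the last two settings the potential takes infinitely many values. To our knowledge, no finitely valued ergodic example without periods was known.

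Our starting point is an idea of Bedford, Dang, Grigorchuk and Lyubich \cite{BDGL}. The Schur renormalization of the Basilica group has an invariant cycle of lines, on which it acts as the Chebyshev map, that is, as the renormalization of a free chain. The Chebyshev interval attracts super-exponentially in the transverse direction. They discard a summable family of bad parameters and find that a set of positive measure is left in its basin. In this way a graph built from finitely many local rules acquires a spectrum of positive length.

We build this picture into $\Z^2$. Our tiles are of two kinds: those of type $1$ line up into horizontal channels, and those of type $0$ are the same tiles with their sides closed. The lattice is not finitely ramified, so the Schur complement now acts on kernels rather than on two parameters. It is still super-exponentially contracting off a small set of resonances.

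\medskip
\noindent$\bullet$ \textbf{Theorem I.} Outside a set of negative energies of small measure, the plane tiled by level-$k$ tiles of type $0$ is an insulator for every $k$. Its opacity per tile grows super-exponentially in $k$.
\medskip

This is Theorem \ref{thm_insulator}. Its proof is a simple multi-scale analysis in the spirit of \cite{FS}, and the insulating tiles then serve as barriers, as in \cite{SS}. Although they contain arbitrarily long pieces of channel, as minimality demands, they screen the channels from the larger scales.

A single channel would be invisible to the invariant measure. We need a positive density of them, and these resonate with one another. We do not follow the resonances individually. Instead, B\'ezout's theorem shows that the spectral measure of a periodic strip has no fine structure (Proposition \ref{prop_strip}). This plays the role that the counting of bands plays in \cite{La}, and leads to the following statement (Theorem \ref{thm_channel}).

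\medskip
\noindent$\bullet$ \textbf{Theorem C.} At a site well inside an infinite channel, the absolutely continuous density of $H_\omega$ is close to $\rho(E+\lambda)$ for most $E\in(-\lambda,0)$.
\medskip

The construction depends on a sequence of inflation factors $M_k$. Infinite channels have positive density if $\sum1/M_k<\infty$, and this condition is sharp (Theorem \ref{thm_sharp}). In particular, the conclusion of (ii) is obtained for special elements of the subshift only. We do not know whether a linearly repetitive potential can have absolutely continuous spectrum almost surely. We also make no claim that our spectra are purely absolutely continuous, nor any claim about the Fibonacci or Penrose models.

\medskip
\noindent\textbf{Structure of the paper}: The notations are collected in \S~\ref{s_not}, and the subshifts are constructed in \S~\ref{s_sub}. We renormalize the insulating tiles in \S~\ref{s_ins} and study the channels in \S~\ref{s_chan}. The Main Theorem and its complements are derived in \S~\ref{s_app}. The appendix treats periodic strips.

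\section{Notations}\label{s_not}

\begin{enumerate}
\item[$\bullet$] Sites are written $n=(x,y)$, and $|n|=\max(|x|,|y|)$. For $S\subset\R$, $|S|$ is the Lebesgue measure.
\item[$\bullet$] $b\ge12$ is an integer. A sequence of integers $(M_k)_{k\ge1}$ is \emph{admissible} if $4b<M_k\le b^2k^2$.
\item[$\bullet$] $L_0=1$, $L_k=M_1\cdots M_k$, and $I_k=\{b,\dots,M_k-b-1\}$.
\item[$\bullet$] $\alpha$ is the arcsine law on $[0,4]$. It is the spectral measure of the free chain, and $\alpha*\alpha=\rho(E)\,dE$.
\item[$\bullet$] $\lambda>0$ and a compact interval $J\subset(-\lambda,0)$ are fixed.
\item[$\bullet$] $\gamma_0>0$ is chosen so that $4e^{\gamma_0}<4-\max J$.
\item[$\bullet$] $a_k=\gamma_0(b/20)^k$, $\gamma_k=a_k/L_k$ and $\eta_k=e^{-a_k}$. Note that $ba_{k-1}=20a_k$ and $\gamma_k\le\gamma_{k-1}/2$.
\item[$\bullet$] For a matrix $A$ indexed by $\Z^2$ and $\gamma\ge0$, $\|A\|_\gamma$ is the supremum of the row sums and column sums of $|A(m,n)|e^{\gamma|m-n|}$.
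\end{enumerate}

The norm $\|\cdot\|_\gamma$ is complete and submultiplicative, and it dominates the operator norm by Schur's test. If $A(m,n)=0$ for $|m-n|<r$, then
\begin{equation}\label{eq_far}
\|A\|_{\gamma'}\le e^{-(\gamma-\gamma')r}\|A\|_\gamma\qquad(0\le\gamma'\le\gamma).
\end{equation}
Since $\log L_{k+1}\le2(k+1)\log(b(k+1))$, for any fixed $s,t>0$ we have
\begin{equation}\label{eq_growth}
\sum_{k\ge1}L_{k+1}^{\,s}\,\eta_k^{\,t}\longrightarrow0\qquad\text{as } b\to\infty,
\end{equation}
uniformly over admissible sequences. The words ``for $b$ large'' always refer to a threshold which is independent of $k$, of the admissible sequence and of $\omega$. Constants $C$ depend at most on $\lambda$ and $J$.

\section{General properties of the subshift}\label{s_sub}

\subsection{The tiles}

For $a\in\{0,1\}$, let $\sigma_k(a)$ be the block indexed by $0\le i,j<M_k$ given by
\[
\sigma_k(1)(i,j)=\one_{I_k}(j),\qquad\sigma_k(0)(i,j)=\one_{I_k}(i)\,\one_{I_k}(j).
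\]
Schematically, with each border standing for $b$ rows or columns,
\[
1\mapsto\begin{pmatrix}0&0&0&0\\1&1&1&1\\1&1&1&1\\0&0&0&0\end{pmatrix},\qquad
0\mapsto\begin{pmatrix}0&0&0&0\\0&1&1&0\\0&1&1&0\\0&0&0&0\end{pmatrix}.
\]
Set $T_0(a)=a$. The tile $T_k(a)$, of side $L_k$, is obtained from $\sigma_k(a)$ by replacing each letter $c$ with $T_{k-1}(c)$. Let $\Omega$ be the set of $\omega\in\{0,1\}^{\Z^2}$ all of whose finite blocks occur in some tile.

A \emph{hierarchy} of $\omega$ is a nested sequence of square grids of meshes $L_k$, whose squares carry labels $0$ or $1$, subject to two rules. On a level-$k$ square labeled $a$, the configuration $\omega$ equals $T_k(a)$, and the subsquares of level $k-1$ are labeled by $\sigma_k(a)$. By a diagonal argument, each $\omega\in\Omega$ has a hierarchy.

\begin{prop}\label{prop_subshift}
The subshift $\Omega$ has the following properties.
\begin{enumerate}
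\item[(i)] If $L_{k-1}<n\le L_k$, then $R(n)\le2nM_kM_{k+1}M_{k+2}$. In particular, $\Omega$ is minimal.
\item[(ii)] It is uniquely ergodic.
\item[(iii)] It is aperiodic.
\end{enumerate}
\end{prop}

\begin{proof}
We begin with (i). An $n\times n$ block is covered by a $2\times2$ array of level-$k$ squares. Along a horizontal strip of level-$(k+1)$ squares, the level-$k$ labels have the form $u(i)\one_{I_{k+1}}(j)$, and they vanish on the top and bottom rows. Hence the labels of our array have the form $u_iv_j$ with $u,v\in\{0,1\}^2$. All such arrays occur in $\sigma_{k+1}(0)$. So the block occurs in $T_{k+1}(0)$, and therefore in both tiles of level $k+2$. Every square of side $2L_{k+2}$ contains one of these tiles.

For (ii), fix a block and let $f_k(a)$ be its number of occurrences in $T_k(a)$, divided by $L_k^2$. Then
\[
f_{k+1}(a)=(1-w_a)f_k(0)+w_af_k(1)+O(1/L_k),
\]
where $w_a\in[1/4,1]$ is the proportion of $1$'s in $\sigma_{k+1}(a)$. The differences $d_k=|f_k(0)-f_k(1)|$ satisfy $d_{k+1}\le\frac34d_k+O(1/L_k)$, so they are summable. It follows that $f_k(0)$ and $f_k(1)$ have a common limit. As each $\omega$ is tiled at every level, the block has a uniform frequency.

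For (iii), suppose that $(p,q)\ne0$ is a period of $\omega$, and take $k$ with $L_{k-1}>|(p,q)|$. By induction on $l$, the tile $T_l(1)$ has a row made of $1$'s, and the first column of $T_l(0)$ vanishes. So $T_k(0)$, and hence $\omega$, contains a horizontal run of more than $L_{k-1}$ ones followed by a zero. This rules out $q=0$. Next, the bottom $L_{k-1}$ rows of a horizontal strip of level-$k$ squares are tiled by $T_{k-1}(0)$, so they contain no run of length $L_{k-1}$. If $q\ne0$, some multiple of $(p,q)$ moves the long run into these rows, which is a contradiction.
\end{proof}

\subsection{Open rows}

\begin{defi}
Fix a hierarchy of $\omega$. A row is \emph{open} if all the squares of all levels which meet it are labeled $1$. A site is \emph{clear} if it lies on an open row, and its height in its level-$1$ square belongs to $\{2b,\dots,M_1-2b-1\}$.
\end{defi}

We shall use the following description of the invariant measure $\bP$. Choose independent uniform digits $(i_k,j_k)\in\{0,\dots,M_k-1\}^2$. They prescribe the position of the level-$(k-1)$ square of the origin in its level-$k$ square, and so they determine nested grids. Almost surely $(i_k,j_k)\in I_k^2$ for infinitely many $k$. For these $k$, both $\sigma_k(0)$ and $\sigma_k(1)$ take the value $1$ at $(i_k,j_k)$, and we label the level-$(k-1)$ square of the origin by $1$. These squares exhaust $\Z^2$ and their labels are compatible. They define an element $\omega\in\Omega$ together with a hierarchy.

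The digits are distributed according to the Haar measure of a $\Z^2$-odometer, and the construction commutes with translations. The law of $\omega$ is thus invariant, and it equals $\bP$.

\begin{lem}\label{lem_clear}
The following properties hold.
\begin{enumerate}
\item[(i)] If $M_k=b^2k^2$, then the origin is clear with probability at least $1-6/b$.
\item[(ii)] If $M_k=4b+1$ for all $k$, then the substitution is primitive, and it has a fixed point $\omega^*\in\Omega$ for which the origin is clear.
\end{enumerate}
\end{lem}

\begin{proof}
Suppose that $j_k\in I_k$ for all $k$. In a square labeled $1$ which contains the origin, all the subsquares meeting the row $y=0$ are labeled $1$, by downward induction on the level. Such squares exhaust the plane, so this row is open. In case (i), the origin is therefore clear with probability at least $1-4b/M_1-\sum_{k\ge2}2b/M_k\ge1-6/b$. In case (ii), both substituted blocks contain both letters. The tiles $T_k(1)$ centered at the origin are nested, and their union is the required $\omega^*$.
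\end{proof}

\section{Renormalization of the insulating tiles}\label{s_ins}

Let $P_k$ be the operator $H_0-\lambda\omega_k$, where $\omega_k$ is the periodic tiling of the plane by $T_k(0)$. In particular $P_0=H_0$. We write $G_k(z)=(P_k-z)^{-1}$.

\begin{thm}\label{thm_insulator}
For $b$ large, there is a compact set $\cG\subset J$ with $|J\setminus\cG|\le4\sum_{k\ge1}L_k^4\eta_k^{1/2}$, such that for all $E\in\cG$ and $k\ge1$ we have $E\notin\spec P_{k-1}$ and
\begin{equation}\label{eq_ins}
\|G_{k-1}(E)\|_{\gamma_{k-1}}\le e^{a_k/10},\qquad\|G_k(E)\|_{\gamma_k}\le e^{3a_k}.
\end{equation}
\end{thm}

\begin{proof}
We pass from $P_{k-1}$ to $P_k$ by changing the potential on the central square $Q_s$, of side $L_k-2bL_{k-1}$, of each level-$k$ square. Thus $P_k=P_{k-1}+U$ with $U=\sum_sU_s$, where $U_s$ is a potential supported on $Q_s$ and $|U_s|\le\lambda$. The $U_s$ are translates of $U_0$ by periods of $P_{k-1}$. Distinct squares $Q_s$ are at distance more than $2bL_{k-1}$.

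Let us first remove the resonances. Set $P'=P_{k-1}+U_0$, and let $\mathcal N_k$ be the part of $\spec P'$ outside $\spec P_{k-1}$. By Floquet theory, the complement of $\spec P_{k-1}$ has at most $L_{k-1}^2+1$ components. Since $U_0$ has rank at most $L_k^2$, each component contains at most $L_k^2$ points of $\mathcal N_k$. So $\#\mathcal N_k\le2L_k^4$, and the set
\[
\cG=\{E\in J:\ \dist(E,\mathcal N_k)\ge\eta_k^{1/2}\text{ for all }k\ge1\}
\]
has the required measure.

Fix $E\in\cG$. Expanding $G_0(E)$ in powers of the adjacency matrix gives $\|G_0(E)\|_{\gamma_0}\le C$, so the first inequality of \eqref{eq_ins} holds at $k=1$ for $b$ large. The second inequality at $k$ implies the first one at $k+1$, since $3a_k\le a_{k+1}/10$ for $b$ large. It remains to deduce the second inequality at $k$ from the first one at $k$.

Write $G=G_{k-1}(E)$. Then $\dist(E,\spec P_{k-1})\ge e^{-a_k/10}$, so that $G'=(P'-E)^{-1}$ has norm at most $e^{a_k/2}$. Let $\chi_s=\one_{Q_s}$ and $\chi=\sum_s\chi_s$. We split
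\[
\chi G\chi=D+X,\qquad D=\sum_s\chi_sG\chi_s .
\]
By the resolvent identity, $1+U_0G$ is invertible on $\ell^2(Q_0)$, with inverse $1-U_0G'$. Hence $1+UD$ is invertible on $\ell^2(\bigcup_sQ_s)$. The operator $\cT=(1+UD)^{-1}U$ is the direct sum of the translates of $U_0-U_0G'U_0$. Each block has at most $L_k^2$ rows and diameter at most $L_k$. So by \eqref{eq_growth}, for $b$ large,
\[
\|\cT\|_{\gamma_k}\le L_k^2\,e^{a_k}(\lambda+\lambda^2)e^{a_k/2}\le e^{2a_k}.
\]
On the other hand, \eqref{eq_far} gives
\[
\|X\|_{\gamma_k}\le e^{-(\gamma_{k-1}/2)\,2bL_{k-1}}\,e^{a_k/10}\le e^{-19a_k}.
\]
Therefore $\|(1+\cT X)^{-1}\|_{\gamma_k}\le2$, and $1+U\chi G\chi=(1+UD)(1+\cT X)$ is invertible. The Schur complement formula shows that $P_k-E$ is invertible, with
\[
G_k(E)=G-G\,(1+U\chi G\chi)^{-1}U\,G=G-G\,(1+\cT X)^{-1}\cT\,G .
\]
We conclude that $\|G_k(E)\|_{\gamma_k}\le e^{a_k/10}+2e^{a_k/5+2a_k}\le e^{3a_k}$.
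\end{proof}

\section{The Chebyshev channels}\label{s_chan}

In this section $\omega\in\Omega$ has a clear site, which we take as the origin. For $k\ge1$, let $\Sigma_k$ be the union of the level-$k$ squares which meet the row $y=0$. This is a horizontal strip of height $L_k$, tiled by $T_k(1)$. It consists of a \emph{core}, which contains the origin, and two \emph{margins} of height $bL_{k-1}$, which are tiled by $T_{k-1}(0)$.

Let $K_k$ be the compression of $H_\omega$ to $\ell^2(\Sigma_k)$. It is invariant under $x\mapsto x+L_{k-1}$, and so has $L_{k-1}L_k$ sites per period. We set
\[
F(z)=\langle\delta_0,(H_\omega-z)^{-1}\delta_0\rangle,\qquad F_k(z)=\langle\delta_0,(K_k-z)^{-1}\delta_0\rangle .
\]

\subsection{Transverse contraction}

The margins hide everything outside $\Sigma_k$, up to an error which is super-exponentially small in $k$.

\begin{prop}\label{prop_screen}
For $b$ large, $E\in\cG$, $k\ge1$ and $z=E+i\eta_k$, we have
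\[
|F(z)-F_k(z)|\le\eta_k^4,\qquad|F_{k+1}(z)-F_k(z)|\le\eta_k^4 .
\]
\end{prop}

\begin{proof}
Let $P$ be the translate of $P_{k-1}$ whose potential agrees with that of $H_\omega$ on the two margins. By \eqref{eq_ins} and a Neumann series, $\|(P-z)^{-1}\|_{\gamma_{k-1}}\le2e^{a_k/10}$.

Put $u=(K_k-z)^{-1}\delta_0$, extended by zero outside $\Sigma_k$, so that $\|u\|\le\eta_k^{-1}$. The vector $f=(P-z)u$ vanishes on the margins, and $\|f\|\le C\eta_k^{-1}$. Choose a pair of consecutive rows in the middle of each margin, and let $\Lambda$ be the union of these four rows. Its distance to the support of $f$ is at least $bL_{k-1}/3$. Since $u=(P-z)^{-1}f$, we get from \eqref{eq_far}
\[
\|\one_\Lambda u\|\le e^{-20a_k/3}\cdot2e^{a_k/10}\cdot Ce^{a_k}\le\eta_k^5 .
\]

Now cut the plane between the two rows of each pair, and let $\varphi$ be the indicator function of the strip between the cuts. Let $\tilde H$ stand for $H_\omega$ or $K_{k+1}$. Then
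\[
(\tilde H-z)\varphi u=\delta_0+r,\qquad r=[H_0,\varphi]u,\qquad\|r\|\le\|\one_\Lambda u\|.
\]
Applying $(\tilde H-z)^{-1}$ and evaluating at the origin, we find that $\langle\delta_0,(\tilde H-z)^{-1}\delta_0\rangle$ differs from $u(0)=F_k(z)$ by at most $\|r\|/\eta_k\le\eta_k^4$.
\end{proof}

\subsection{A set of energies of positive measure}

Proposition \ref{prop_screen} compares two consecutive strips at the resolution $\eta_k$. To reach the resolution $\eta_{k+1}$, we use the following property of periodic operators. Its proof is given in the appendix.

\begin{prop}\label{prop_strip}
Let $K$ be the compression to a horizontal strip of a Schr\"odinger operator on $\Z^2$. Assume that $K$ is periodic in $x$, with $n$ sites per period. Let $\Phi$ be the Borel transform of its spectral measure at some site, and let $0<\eta'\le\eta\le1$. Then
\[
|\im\Phi(E+i\eta)-\im\Phi(E+i\eta')|\le8\eta^{1/8}
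\]
for all real $E$ outside a set of measure at most $C_1n^3\eta^{1/4}$, where $C_1$ is an absolute constant.
\end{prop}

The first strip can be analyzed directly.

\begin{lem}\label{lem_first}
As $b\to\infty$, the function $\pi^{-1}\im F_1(\cdot+i\eta_1)$ tends to $\rho(\cdot+\lambda)$ in $L^1(\R)$, uniformly in the admissible sequence, in $\omega$ and in the clear site.
\end{lem}

\begin{proof}
The potential on $\Sigma_1$ depends on $y$ only. So the spectral measure of $K_1$ at the origin is $\alpha*\nu$, where $\nu$ is a spectral measure of the transverse operator, supported in $[-\lambda,4]$. As the origin is clear, the transverse potential equals $-\lambda$ within distance $b$ of it. Hence $\nu$ has the same first $2b$ moments as the translate of $\alpha$ by $-\lambda$, and it converges weakly to this translate. Since $\alpha$ is absolutely continuous, the density of $\alpha*\nu$ converges in $L^1$ to $\rho(\cdot+\lambda)$. Finally, convolution with the Poisson kernel is a contraction of $L^1$, and it tends strongly to the identity as $\eta_1\to0$.
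\end{proof}

\begin{thm}\label{thm_channel}
Let $\varepsilon>0$, and let $b$ be large. For any admissible sequence, any $\omega\in\Omega$ and any clear site, let $\rho_\omega$ be the density of the absolutely continuous part of the spectral measure of $H_\omega$ at that site. Then there is a set $S\subset\cG$ with $|J\setminus S|\le\varepsilon$ on which
\[
|\rho_\omega(E)-\rho(E+\lambda)|\le\varepsilon .
\]
\end{thm}

\begin{proof}
Apply Proposition \ref{prop_strip} to $K_{k+1}$, with $\eta=\eta_k$ and $\eta'=\eta_{k+1}$. The exceptional set $B_k$ has measure at most $C_1L_{k+1}^6\eta_k^{1/4}$. For $E\in\cG\setminus B_k$, we compare successively the imaginary parts of
\[
F(E+i\eta_k),\quad F_k(E+i\eta_k),\quad F_{k+1}(E+i\eta_k),\quad F_{k+1}(E+i\eta_{k+1}),\quad F(E+i\eta_{k+1}).
\]
The third step is controlled by Proposition \ref{prop_strip}, and the other three by Proposition \ref{prop_screen}. This gives
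\[
|\im F(E+i\eta_{k+1})-\im F(E+i\eta_k)|\le3\eta_k^4+8\eta_k^{1/8}.
\]
For almost every $E$, $\im F(E+i\eta)$ tends to $\pi\rho_\omega(E)$ as $\eta\to0$. So for almost every $E\in\cG\setminus\bigcup_kB_k$,
\[
|\pi\rho_\omega(E)-\im F_1(E+i\eta_1)|\le\eta_1^4+\sum_{k\ge1}\big(3\eta_k^4+8\eta_k^{1/8}\big).
\]
By \eqref{eq_growth}, the right hand side tends to zero as $b\to\infty$, and so do $|J\setminus\cG|$ and $\sum_k|B_k|$. Lemma \ref{lem_first} and Chebyshev's inequality complete the proof.
\end{proof}

\section{Application to the spectral type}\label{s_app}

\subsection{Proof of the Main Theorem}

Choose $J\subset(-\lambda,0)$ with $\int_J\rho(E+\lambda)\,dE>N(\lambda)-\varepsilon/4$. Since $\rho$ is integrable, Theorem \ref{thm_channel}, applied with a small enough tolerance, shows that for $b$ large and every clear site $n$,
\[
\langle\delta_n,\Pi_{ac}(\omega)\delta_n\rangle\ge\int_S\rho_\omega\ge N(\lambda)-\varepsilon/2 .
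\]
We may also assume that $6/b\le\varepsilon/2$.

For (i), take $M_k=b^2k^2$. By Proposition \ref{prop_subshift}, $\Omega$ is minimal, uniquely ergodic and aperiodic. If $L_{k-1}<n$, then $k\le1+\log_2n$, so $R(n)=O(n\log^6n)$. The integral bound follows from Lemma \ref{lem_clear}(i). The event $\{\Pi_{ac}(\omega)\ne0\}$ is translation invariant and has positive probability, so it has probability one.

For (ii), take $M_k=4b+1$, and use Proposition \ref{prop_subshift} and Lemma \ref{lem_clear}(ii). \qed

\begin{cor}\label{cor_dim}
For every $d\ge2$, there is a finitely valued, minimal, uniquely ergodic family of potentials on $\Z^d$, none of which has a non-zero period, for which the Schr\"odinger operator almost surely has absolutely continuous spectrum.
\end{cor}

\begin{proof}
Take $V=-\lambda\omega(n_1,n_2)+\sum_{j\ge3}v_j(n_j)$, where $\omega$ is as in (i) and the $v_j$ range independently over the Fibonacci subshift. The product action of $\Z^d$ is minimal and uniquely ergodic. A translation which preserves $V$ changes each summand by a constant. This constant vanishes because the summands are bounded, so the translation is trivial. The spectral measure of $V$ at a site is a convolution of the spectral measures of the summands, and convolution with a probability measure preserves absolute continuity.
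\end{proof}

\subsection{Sharpness of the summability condition}

If $\sum1/M_k<\infty$, then the proof of Lemma \ref{lem_clear} shows that the origin is clear with positive probability. Hence, for $b$ large, $\cG$ almost surely carries absolutely continuous spectrum. In the opposite case it carries no spectral measure at all.

\begin{thm}\label{thm_sharp}
If $b$ is large and $\sum_k1/M_k=\infty$, then $\one_\cG(H_\omega)=0$ for $\bP$-almost every $\omega$.
\end{thm}

\begin{proof}
By the second Borel--Cantelli lemma, almost surely $b/3\le j_{k+1}<2b/3$ for infinitely many $k$. For such $k$, the origin lies in a horizontal strip tiled by $T_k(0)$, at distance at least $bL_k/4$ from its complement. Let $P$ be the translate of $P_k$ which agrees with $H_\omega$ on this strip.

Suppose that $E\in\cG$, that $H_\omega\psi=E\psi$, and that $|\psi(n)|\le(1+|n|)^s$ for some $s$. Then $f=(P-E)\psi$ vanishes on the strip, and $|f|\le\lambda|\psi|$. Since the kernel of $(P-E)^{-1}$ decays exponentially, $\psi=(P-E)^{-1}f$. For a fixed site $m$ and for large $k$ as above, \eqref{eq_ins} gives
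\[
|\psi(m)|\le\lambda e^{3a_k}\sup_{|n|\ge bL_k/4}e^{-\gamma_k|n|/2}(1+|n|)^s\le\lambda e^{3a_k-ba_k/8}(bL_k)^s .
\]
The right hand side tends to zero, so $\psi=0$. But spectrally almost every energy has a non-zero polynomially bounded solution \cite[\S~7.1]{Ki}. Hence $\cG$ has zero spectral measure.
\end{proof}

\section{Appendix: Spectral measures of periodic strips}

We prove Proposition \ref{prop_strip}. Let $\mu$ be the spectral measure in question. We first describe its shape.

\begin{lem}\label{lem_monotone}
There is a set $Z\subset\R$ with $\#Z=O(n^3)$ such that $\mu$ is the sum of a measure carried by $Z$ and a density $g=\sum_ig_i$. The sum is finite, and each $g_i$ is non-negative, monotone on an interval with endpoints in $Z$, and zero outside that interval.
\end{lem}

\begin{proof}
By Floquet theory, $\mu=\int_{-\pi}^\pi\mu_\theta\,d\theta/2\pi$. Here $\mu_\theta$ is the spectral measure of a fixed unit vector for an $n\times n$ Hermitian matrix $K(\theta)$, whose entries are linear combinations of $1$ and $e^{\pm i\theta}$. By Rellich's theorem \cite[Theorem II.6.1]{Ka}, the eigenvalues and eigenprojections of $K(\theta)$ can be chosen real-analytic in $\theta\in\R$. Thus $\mu_\theta=\sum_jw_j\delta_{E_j}$, with at most $n$ distinct analytic functions $E_j$ and with analytic weights $w_j\not\equiv0$. In the variable $s=\tan(\theta/2)$, the measure $\mu$ is the sum of the images under $E_j$ of $w_j\,ds/(\pi(1+s^2))$. By Cramer's rule,
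\[
\sum_j\frac{w_j(s)}{E_j(s)-z}=\frac{A(s,z)}{D(s,z)},
\]
where $A$ and $D$ are coprime polynomials of degree at most $3n$.

A constant $E_j$ contributes an atom, which we put in $Z$. Suppose that $E_j$ is not constant, and let $\mathcal C$ be its graph. Then $D$ vanishes on $\mathcal C$. By analyticity, so does one of its irreducible factors $\Gamma$, and we write $D=\Gamma D_1$. By B\'ezout's theorem, a polynomial of degree $O(n)$ is either divisible by $\Gamma$, or has $O(n^2)$ zeros on $\mathcal C$.

None of $A$, $D_1$, $\Gamma_z$, $\Gamma_s$ is divisible by $\Gamma$. For $A$, this is coprimality. For $D_1$, it holds because the poles in $z$ are simple. The derivatives have smaller degree than $\Gamma$, and they are non-zero because $\mathcal C$ is contained in neither a vertical nor a horizontal line. Away from the zeros of these four polynomials, we have on $\mathcal C$
\[
E_j'=-\frac{\Gamma_s}{\Gamma_z},\qquad w_j=-\frac A{D_1\Gamma_z},\qquad\frac{w_j}{\pi(1+s^2)E_j'}=\frac AB,
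\]
where $B=\pi(1+s^2)D_1\Gamma_s$. The derivative of $A/B$ along $\mathcal C$ equals $\Psi/(B^2\Gamma_z)$, with
\[
\Psi=(A_sB-AB_s)\Gamma_z-(A_zB-AB_z)\Gamma_s .
\]
Remove from $\mathcal C$ the zeros of the four polynomials, and also those of $\Psi$ unless $\Psi$ vanishes identically on $\mathcal C$. This leaves $O(n^2)$ arcs. On each of them $E_j$ is strictly monotone and $|A/B|$ is monotone. Such an arc contributes to $\mu$ the monotone density $|A/B|$ on an interval, whose endpoints we put in $Z$. Summing over $j$ gives the result.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_strip}]
Set $r=\eta^{1/4}$ and $Y=\{E:\dist(E,Z)\ge2r\}$. The complement of $Y$ has measure at most $4r\,\#Z$.

Let $m_i=\int g_i$, so that $\sum_im_i\le1$. Shorten the interval of $g_i$ by $r$ at both ends. By monotonicity, both $g_i$ and its total variation are at most $m_i/r$ on the shortened interval. Therefore
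\[
g\le\frac1r\ \text{ on }Y,\qquad\int_Y|g(E+h)-g(E)|\,dE\le\frac{|h|}r\quad\text{for }|h|\le r .
\]
For $0<t\le\eta$ and $E\in Y$, we write $\im\Phi(E+it)-\pi g(E)$ as
\[
\int_{|h|\le r}\frac{t\,(g(E+h)-g(E))}{h^2+t^2}\,dh+\int_{|E'-E|>r}\frac{t\,d\mu(E')}{(E'-E)^2+t^2}-g(E)\int_{|h|>r}\frac{t\,dh}{h^2+t^2}.
\]
The last two terms are together bounded by $3\eta/r^2=3\eta^{1/2}$. Since $t|h|/(h^2+t^2)\le\sqrt{t/|h|}$, the first term has norm at most $4\sqrt{\eta/r}=4\eta^{3/8}$ in $L^1(Y)$. It is thus at most $\eta^{1/8}$ outside a set of measure $4\eta^{1/4}$. Off this set,
\[
|\im\Phi(E+it)-\pi g(E)|\le4\eta^{1/8}.
\]
Taking $t=\eta$ and $t=\eta'$ proves the proposition.
\end{proof}

\end{document}
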